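# Universality below the eigenvalue spacing: level repulsion and smallest gaps for Wigner matrices without smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local limit theorem for the bulk eigenvalues of generalized Wigner matrices, with no regularity assumption on the entries. The correlation functions agree with those of the GOE or GUE down to $\exp(-N^c)$ times the mean spacing, including their vanishing on the diagonals. This gives the Wegner and level repulsion estimates of Erdős, Schlein and Yau for discrete entries, with exact exponents and constants. We also prove that the smallest bulk gaps are asymptotically Poisson. In the real case we treat the whole spectrum. For a symmetric $N\times N$ matrix of independent signs, the smallest gap exceeds $s/N$ with probability tending to $e^{-s^2/16}$.

## 1. Introduction

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). A *generalized Wigner matrix* is a self-adjoint $N\times N$ matrix $H$ over $\mathbb F$ whose entries $h_{ij}$, $i\le j$, are independent and centered, with
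$$\frac cN\le \mathbb E|h_{ij}|^2\le \frac CN,\qquad \sum_j\mathbb E|h_{ij}|^2=1,\qquad \mathbb P(\sqrt N|h_{ij}|>t)\le Ce^{-t^c}.$$
For $\beta=2$, the real and imaginary parts of each off-diagonal entry are independent and have comparable variances. The entries may take only two values.

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues and $\varrho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$. Let $p_k$ be the limiting bulk $k$-point function of the GOE or GUE at unit density. Put
$$\Delta(x)=\prod_{i<j}(x_j-x_i),\qquad d=d_k=k+\beta k(k-1)/2 .$$

### Previous results

*Correlation functions.* Fixed energy universality holds against test functions on the scale $1/N$ [BEYY], with a polynomial rate [LSY]. Pointwise convergence, such as that of the density of states in [MS], needs smooth entries.

*Repulsion.* Let $\mathcal N_I$ count the eigenvalues in a bulk interval $I$ of length $\varepsilon/N$. Erdős, Schlein and Yau [ESY] proved $\mathbb P(\mathcal N_I\ge k)\le C\varepsilon^{k^2}$ for $\beta=2$ and smooth entries.

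For discrete real entries the known bounds have smaller exponents. Nguyen, Tao and Vu [NTV] bound the probability that a given gap is below $\varepsilon/N$ essentially by $\varepsilon$, whereas the GOE value is of order $\varepsilon^2$. Campos, Jenssen, Michelen and Sahasrabudhe [CJMS] obtain $C\varepsilon+e^{-cN}$ for a gap and for the least singular value; see also [SW]. Nguyen's bound [N] has a nearly optimal exponent for large $k$, but is vacuous for $k\le2$.

*Smallest gaps.* The Gaussian cases are treated in [BB, FTW]. Bourgade [B] proved universality in the bulk under a smoothness assumption and asked whether that assumption is needed. For atomic real entries, the known lower bound on the smallest gap was $N^{-2-o(1)}$ [NTV], against the predicted order $N^{-3/2}$. Zhang [Z] treated complex entries supported on sufficiently many points. He conjectured the real case and, more strongly, that two points suffice in both classes.

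### New results

**Theorem 1 (local limit theorem).** Fix $k\ge1$ and $\kappa,R>0$. There is $c>0$ such that, for large $N$, all $|E|\le2-\kappa$, and every box $Q\subset[-R,R]^k$ with sides at least $\exp(-N^c)$,
$$\Big|\,\mathbb E\,\#\Big\{\text{distinct }i_1,\dots,i_k:\ \big(N\varrho(E)(\lambda_{i_j}-E)\big)_{j\le k}\in Q\Big\}-\int_Qp_k\Big|\le N^{-c}\int_Q|\Delta|^\beta .$$

The error vanishes on the diagonals to the same order as $p_k$. Some lower bound on the scale is necessary, since a sign matrix has two equal rows with probability at least $2^{-N}$.

**Corollary 2 (sharp Wegner estimate and level repulsion).** Let $|E|\le 2-\kappa$, and let $I\ni E$ have length $\varepsilon/(N\varrho(E))$, where $\exp(-N^c)\le\varepsilon\le1$. Then
$$\mathbb P(\mathcal N_I\ge k)=\big(a_{k,\beta}+O(\varepsilon+N^{-c})\big)\,\varepsilon^{k+\beta k(k-1)/2}.$$
The constants $a_{k,\beta}>0$ are universal, with $a_{1,\beta}=1$ and $a_{2,\beta}=\pi^2/36$.

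**Theorem 3 (smallest gaps).**

(a) On $(-2,2)\times[0,\infty)$, the points $\big(\lambda_i,\ N^{\frac{\beta+2}{\beta+1}}(\lambda_{i+1}-\lambda_i)\big)$ converge in distribution to the Poisson process of intensity
$$\tfrac{\beta\pi^2}{6}\,\varrho(E)^{\beta+2}u^\beta\,dE\,du. \tag{1.1}$$

(b) For $\beta=1$ and every $s\ge0$,
$$\mathbb P\Big(N^{3/2}\min_{1\le i<N}(\lambda_{i+1}-\lambda_i)>s\Big)\longrightarrow e^{-s^2/16}.$$

Part (a) answers Bourgade's question and proves the strong form of Zhang's conjecture. We do not prove a complex analogue of (b), and we do not reach the scale $e^{-cN}$ of the upper bounds in [CJMS].

### Method

The main tool is a smoothing principle (Proposition 4). One may add a smooth noise of size $N^{-\delta}$ to a $k\times k$ corner of $H$ at a cost of only $\exp(-N^c)$. This noise is much larger than the entries. Given the noise, repulsion follows from a deterministic volume bound. Moreover, a change in any entry of $H$ can be cancelled by a change in the corner. This makes the Lindeberg method of [TV, EYY2] work at all the scales we consider.

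Lemma 5 adapts the least common denominator method of [RV, V, LTV]. The decoupling of quadratic forms is in the spirit of [V, CJMS]. Counting eigenvalues by determinants of $\operatorname{Im}G$ goes back to Minami [M].

## 2. Conventions and quoted results

Throughout, $N$ is large. A quantity is *negligible* if it is $O(\exp(-N^c))$ for some $c>0$. An event holds *with very high probability* (w.v.h.p.) if its complement has negligible probability.

A quantity is *tame* if it is at most $\exp(N^\gamma)$, where $\gamma>0$ is sufficiently small in terms of the fixed parameters. Decreasing $\gamma$ preserves all bounds already proved. We may therefore treat a tame multiple of a negligible quantity as negligible.

Put $x_\alpha=N\lambda_\alpha$, let $u_\alpha$ be orthonormal eigenvectors, and let $G(z)=(H-z)^{-1}$. Define
$$\mu_k(f)=\mathbb E\sum_{\alpha_1,\dots,\alpha_k\text{ distinct}}f(x_{\alpha_1},\dots,x_{\alpha_k}).$$
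We write $L=N^\delta$, with $\delta\in(0,1/10)$ small and fixed. In bounds of the form $L^C$, the exponent $C$ does not depend on $\delta$.

**(I1) Local law** [EYY1, Theorems 2.1, 2.2]. For each $\tau>0$, the following hold w.v.h.p.:

- $|G_{ij}(E+i\eta)-m_{sc}(E+i\eta)\delta_{ij}|\le N^{-\tau/4}$ for $|E|\le5$ and $N^{\tau-1}\le\eta\le1$, where $m_{sc}$ is the Stieltjes transform of $\varrho$;
- $|\mathcal N_I-N\int_I\varrho|\le N^\tau$ for every interval $I$;
- $\|H\|\le2+N^{\tau-2/3}$.

These bounds persist if the row sums of the variances are $1+O(1/N)$. Indeed, such a matrix is $D\tilde HD$, with $\tilde H$ generalized Wigner and $D=1+O(1/N)$ diagonal.

Call a matrix *$L$-regular* if its norm is at most $3$ and $|G_{ij}(E+iL/N)|\le C$ for all $i,j$ and $|E|\le5$. Since $\eta\operatorname{Im}G_{ii}$ increases with $\eta$, regularity implies
$$|G_{ij}(E+i\eta)|\le \frac{CL}{N\eta}\quad(0<\eta\le L/N),\qquad \|u_\alpha\|_\infty^2\le \frac{CL}N. \tag{2.1}$$
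By (I1) and Schur's formula, $H$ and its minors of size $N-k$ are $N^\tau$-regular w.v.h.p. By the resolvent identity, so are all their perturbations that have $O(1)$ nonzero entries and norm $o(1)$.

We also use the standard large deviation bounds [EYY2, Appendix B]. A centered linear or quadratic form in independent centered variables with tails $Ce^{-t^c}$ is w.v.h.p. at most $N^\tau$ times the $\ell^2$ norm of its coefficients.

**(I2) A Gaussian divisible partner.** Let $t=N^{-1/4}$. There is a matrix
$$H'=e^{-t/2}H_0+\sqrt{1-e^{-t}}\,H^{G},$$
with $H_0$ generalized Wigner and $H^G$ an independent GOE or GUE matrix, that matches $H$ as follows. The off-diagonal real coordinates of $H$ and $H'$ have the same first three moments, and their fourth moments differ by $O(tN^{-2})$. The diagonal variances differ by $O(t/N)$. This is [EYY3, Lemma 3.4], applied to each off-diagonal coordinate. Primed quantities below refer to $H'$.

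**(I3) Fixed energy universality with a rate** [LSY, Theorem 2.2 and the remark after it]. There are $c_0>0$ and $q$ such that, for $|E|\le2-\kappa$ and smooth $g$ supported in a fixed compact set,
$$\Big|\mu_k'\big(g(\cdot-NE)\big)-\int g(x)\,\varrho(E)^kp_k(\varrho(E)x)\,dx\Big|\le CN^{-c_0}\|g\|_{C^q}.$$
As usual, (I1) replaces the free convolution density of [LSY] by $\varrho$, and the Gaussian correlation functions converge at a polynomial rate. The theorem is stated there for each fixed $g$. The uniform boundedness principle supplies the norm $\|g\|_{C^q}$.

**(I4) Coupling of gaps.** Let $\gamma_i$ be the semicircle quantiles. The eigenvalues of $H'$ can be coupled with Gaussian eigenvalues $\lambda_i^G$ so that, with probability $1-O(N^{-D})$ for every $D$,
$$|(\lambda'_{i+1}-\lambda'_i)-(\lambda^G_{i+1}-\lambda^G_i)|\le N^{-5/3}\quad\text{whenever }|\gamma_i|\le2-\kappa .$$
This follows from [B, Corollary 3.3], whose bound is $N^\tau/(N^2t)$.

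For Theorem 3(b) only, we need the same statement for $\beta=1$ and $\kappa=N^{-o(1)}$. The homogenization theorem of [LX] gives
$$|\lambda_i'-\lambda_i^G-e^{-t/2}\bar u_i|\le \frac{N^\tau}{N^2t\,\varrho(\gamma_i)^{3}},\qquad \bar u_i=\frac1{N\operatorname{Im}m_{sc}(\gamma_i^t)}\operatorname{Im}\sum_j\frac{\lambda'_j(0)-\lambda_j^G(0)}{\gamma_j-\gamma_i^t}.$$
Here $\gamma_i^t=\gamma_i\cosh\frac t2+\mathrm i\sqrt{4-\gamma_i^2}\sinh\frac t2$, and $\lambda'(0),\lambda^G(0)$ are the initial spectra of the coupled flows. Rigidity gives $|\bar u_{i+1}-\bar u_i|\le N^\tau/(N^2t)$ in this range, which yields the statement.

**(I5) Gaussian small gaps.** Theorem 3(a) holds for the GOE and GUE ([BB, FTW]; in this form, [B, Theorem 1.2]). For the GOE, consider the number of all pairs of eigenvalues at distance at most $sN^{-3/2}$. Its factorial moments converge to those of a Poisson variable of mean $s^2/16$ [FTW, proof of Theorem 1].

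## 3. The smoothing principle

Let $\mathrm{Herm}_k$ be the space of self-adjoint $k\times k$ matrices over $\mathbb F$. Its real dimension is $d$. Fix $J\subset\{1,\dots,N\}$ with $|J|=k$. For $a\in\mathrm{Herm}_k$, write $H+a$ for the result of adding $a$ to the block $H_{JJ}$.

In Sections 3 and 4, $H$ may be replaced by $H+A$. Here $A$ is deterministic and self-adjoint, with $O(1)$ nonzero entries and norm $o(1)$. The set $J$ must then avoid the nonzero rows of $A$.

For $N^{-0.35}\le\omega\le1$, put
$$I_\omega=\{E:\ |E|\le2-\omega^2+(N\omega)^{-1}\}.$$
Fix a real even function $K_0$ on $\mathrm{Herm}_k$ such that $\hat K_0=1$ on the unit ball and $|\partial^qK_0(a)|\le C_qe^{-\sqrt{|a|}}$. For example, take $\hat K_0$ to be a Gevrey bump function. Rescale $K_0$ to width $\omega/L^2$, keeping its integral, and cut it off smoothly at radius $\omega/L$. The resulting signed kernel $K$ satisfies
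$$\operatorname{supp}K\subset\{|a|\le\omega/L\},\qquad \|K\|_1\le C,\qquad |\partial^qK|\le C_q(L^2/\omega)^{d+q}.$$
Also, $1-\hat K(\Theta)$ is negligible for $|\Theta|\le L^2/\omega$.

For $y\in\mathbb R^k$ and $0<\varepsilon\le1$, let $z_j=(y_j+i\varepsilon)/N$ and $\phi_j(x)=\varepsilon^2/((x-y_j)^2+\varepsilon^2)$. With $v_\alpha=\sqrt N\,u_\alpha|_J\in\mathbb F^k$, define
$$\Pi_j=\varepsilon\operatorname{Im}G(z_j)_{JJ}=\sum_\alpha\phi_j(x_\alpha)v_\alpha v_\alpha^*. \tag{3.1}$$

**Proposition 4.** Let $y/N\in I_\omega^k$ and let $1/\varepsilon$ be tame. Let $F(H)=f(\Pi_1,\dots,\Pi_k)$, where $f$ has tame supremum and tame Lipschitz constant on $\{0\le\Pi_j\le N\}$. Then
$$\mathbb EF(H)-\int K(a)\,\mathbb EF(H+a)\,da\quad\text{is negligible.}$$

Let $n=N-k$, let $B=H_{J^cJ^c}$, and let $X=H_{J^cJ}$. We need two lemmas.

### Almost invariant subspaces have no arithmetic structure

Fix $m$ and $C_0$. Let $Y\in\mathbb F^{n\times k}$ be deterministic with $\|Y\|\le C_0$. Call $Q\in\mathbb F^{n\times m}$, with rows $q_l$, a *frame* if
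$$Q^*Q=1,\qquad \max_l|q_l|\le N^{-1/4},\qquad BQ=Q\Lambda+Y\Gamma\ \text{ for some }\|\Lambda\|,\|\Gamma\|\le C_0 .$$
Let $\zeta\in\mathbb F^n$ be deterministic. Call $l$ *active* if $1/C_0\le|\zeta_l|\le C_0$, and assume that at least $n/C_0$ indices are active.

**Lemma 5.** There is $c>0$ such that the following holds outside an event of probability $e^{-N}$. If $\|B\|\le3$, then every frame satisfies
$$\sum_l\sin^2\operatorname{Re}(\bar\zeta_l\,q_l\theta)\ge N^c\qquad\text{for all }\theta\in\mathbb F^m\text{ with }L\le|\theta|\le e^{N^c}.$$

*Proof.* Let $T=\lceil N^{2c}\rceil$, with $c$ small in terms of $\delta,m,C_0$. For $i\ne l$ and $t\in\mathbb F$, put
$$\psi_{il}(t)=1-\big|\mathbb E\exp\big(\mathrm i\operatorname{Re}(\sqrt NB_{il}t)\big)\big|^2 .$$
Let $\psi_{ll}$ be any one of these functions. Add an extra row index $*$, with $\psi_{*l}(t)=\sin^2\operatorname{Re}(\bar\zeta_lt)$ for active $l$ and $\psi_{*l}=0$ otherwise.

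For $i\ne*$ we have $\psi_{il}(t)=2\mathbb E\sin^2(\frac12\operatorname{Re}\xi t)$, where $\xi$ is a symmetrized rescaled entry. Hence every $\sqrt{\psi_{il}}$ is even, subadditive and $C$-Lipschitz. For $i\ne*$, also $\psi_{il}(t)\ge|t|^2/C$ when $|t|\le1/C$.

Consequently, if $g\in\mathbb F$ is an isotropic Gaussian of variance $\sigma^2$ and $l$ is active, then
$$\mathbb P\big(\sqrt{\psi_{il}(g)}\le s\big)\le Cs(1+1/\sigma). \tag{3.2}$$
For $i=*$ this is immediate. For $i\ne*$, two points of the sublevel set are either within $Cs$ of each other or more than $1/C$ apart, which gives (3.2).

For a set $S$ of indices, put $\Psi_{iS}(w)=\sum_{l\in S}\psi_{il}(w_l)$. Then $\sqrt{\Psi_{iS}}$ is $C$-Lipschitz on $\ell^2$.

*Step 1: the critical scale.* Suppose a frame $Q$ violates the conclusion. Partition the indices into $T$ blocks so that each block $S$ has the following properties:

- $|S|\le2n/T$;
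- $S$ contains at least $n/(2C_0T)$ active indices;
- $\sum_{l\in S}q_l^*q_l\ge1/(2T)$.

A random partition works, by Chebyshev's inequality and the bound $\sum_l|q_l|^4\le mN^{-1/2}$.

Let $D_S$ be the least value of $|\theta|\ge L$ for which $\Psi_{iS}(Q\theta)\le T$ for some $i$, where $i=*$ is allowed. By assumption, $D_S\le e^{N^c}$ for every block. Let $S_0$ maximize $D_S$, and choose a power of two $D$ with $D<D_{S_0}\le2D$.

*Step 2: rounding.* Round $Q$ to $Q'$ on the grid of mesh $1/(D\sqrt N)$. Round $\Lambda,\Gamma$ to $\Lambda',\Gamma'$ on the grid of mesh $1/D$. Then $\|Q-Q'\|_{HS}\le C/D$, and
$$\|BQ'-Q'\Lambda'-Y\Gamma'\|_{HS}\le C/D. \tag{3.3}$$
The block $S_0$ satisfies
$$\Psi_{iS_0}(Q'\theta)\ge C^{-1}\min(|\theta|^2/T,\ T)\qquad(i\ne*,\ |\theta|\le D). \tag{3.4}$$
For $|\theta|\le L$, this uses the quadratic lower bound on $\psi_{il}$ and $D\ge L/2\gg\sqrt T$. For larger $|\theta|$, it uses the definition of $D_{S_0}$.

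On the other hand, each block $S$ has an index $i_S$ and a vector $\theta_S$ with integer real coordinates such that $L/2\le|\theta_S|\le3D$ and $\Psi_{i_SS}(Q'\theta_S)\le2T$. By Markov's inequality, there is a set $\mathcal A$ of at least $n/(2C_0)$ active indices with
$$\sqrt{\psi_{i_Sl}(q_l'\theta_S)}\le CT/\sqrt N\qquad(l\in\mathcal A\cap S). \tag{3.5}$$
There are at most $(CT)^n$ choices for all these data other than $Q'$.

*Step 3: counting $Q'$.* Fix those data. Each $Q'$ is the centre of a grid cell of volume $(D\sqrt N)^{-\beta mn}$. Throughout the cell, the Hilbert–Schmidt norm is bounded and (3.5) holds with a larger constant.

On a bounded ball, the density of a matrix of independent Gaussians of variance $1/N$ is at least $(\sqrt N/C)^{\beta mn}$. Apply (3.2) to its independent rows, with $\sigma\ge L/(2\sqrt N)$. It follows that the number of possible $Q'$ is at most
$$(CD)^{\beta mn}(CT/L)^{n/(2C_0)}.$$

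*Step 4: the probability of (3.3).* Fix $Q'$ satisfying (3.4). Condition on all entries of $B$ except those with $i\notin S_0$, $l\in S_0$ and their transposes. The rows $Z_i$, $i\notin S_0$, of $\sqrt N(BQ'-Q'\Lambda'-Y\Gamma')$ are then independent. Esseen's inequality and (3.4) give
$$\mathbb Ee^{-D^2|Z_i|^2}\le CD^{-\beta m}\int_{|\theta|\le D}e^{-\Psi_{iS_0}(Q'\theta)/2}\,d\theta\le CT^mD^{-\beta m}.$$
Since (3.3) implies $D^2\sum_i|Z_i|^2\le CN$, its probability is at most $(CT^m)^nD^{-\beta m(n-|S_0|)}$.

Finally, $D^{\beta m|S_0|}\le C^n$. The union bound is therefore at most $(CT^{m+1})^n(CT/L)^{n/(2C_0)}$. For small $c$ this is below $e^{-N}$. ∎

### Rational functions of the minor

Let $\mathcal R$ be the space of functions $p/P$, where $P(\lambda)=\prod_j(\lambda-z_j)(\lambda-\bar z_j)$ and $p$ is a polynomial over $\mathbb F$ of degree less than $2k$. Put $\operatorname{res}r=\lim_{\lambda\to\infty}\lambda r(\lambda)$. For $r\in\mathcal R^k$, let
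$$w(r)=\sum_{p\le k}r_p(B)Y_p,$$
where $Y_p$ are the columns of $Y$.

**Lemma 6.** Let $y,\varepsilon$ be as in Proposition 4. Let $Y$ be independent of $B$, with independent centered entries having variances of order $1/N$ and the same type of tails as $H$. Then w.v.h.p., for all $r\in\mathcal R^k$,
$$\|w(r)\|_\infty\le N^{-1/4}\|w(r)\|,\qquad \|w(r)\|\ge L^{-4/5}\omega\sqrt N\,|\operatorname{res}r|. \tag{3.6}$$

*Proof.* Let $\tau=\delta/4$ and condition on $B$. We may assume that $B$ is $N^\tau$-regular. By interlacing, we may also assume that its eigenvalue counts are as in (I1), up to $O(1)$. In this proof, $\lambda_\alpha$ denotes the eigenvalues of $B$.

Start with the set $\mathcal O$ of all indices. Repeatedly delete an index $\alpha$ for which some $r\in\mathcal R$ satisfies
$$|r(\lambda_\alpha)|^2>N^{-\tau}\sum_{\alpha'\in\mathcal O}|r(\lambda_{\alpha'})|^2 .$$
Each deletion multiplies the Gram determinant of the basis $(\lambda^p/P)_{p<2k}$ in $\ell^2(\mathcal O)$ by at most $1-N^{-\tau}$. Initially this determinant is at most $(N/\varepsilon)^C$. It stays above a positive constant as long as $2k$ macroscopically separated eigenvalues remain. Since $1/\varepsilon$ is tame, the process stops after at most $N^{2\tau}$ deletions.

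Take a real orthonormal basis $(e_\nu)$ of $\mathcal R$ in $\ell^2(\mathcal O)$. Then $e_\nu(\lambda_\alpha)^2\le N^{-\tau}$ on $\mathcal O$. Let $P_{\mathcal O}$ be the spectral projection of $B$ onto $\mathcal O$, and consider the $2k^2$ vectors $e_\nu(B)P_{\mathcal O}Y_p$. Their expected Gram matrix is at least $c/N$. By the large deviation bounds, w.v.h.p. the Gram matrix differs from its mean by $O(N^{-1-\tau/4})$, and every coordinate of these vectors is $O(N^{\tau-1})$. Thus, for all $r$,
$$\|P_{\mathcal O}w\|^2\ge\frac cN\sum_p\sum_{\alpha\in\mathcal O}|r_p(\lambda_\alpha)|^2,\qquad \|P_{\mathcal O}w\|_\infty\le CN^{\tau-1/2}\|w\|. \tag{3.7}$$
The rest of $w$ is a combination of at most $N^{2\tau}$ delocalized eigenvectors. Its supremum norm is therefore at most $N^{2\tau-1/2}\|w\|$. This proves the first bound in (3.6).

For the second bound, fix a nonzero $r\in\mathcal R$ and put $E_j=y_j/N$. Consider the boundedly many points given by the zeros of $r$, the $z_j,\bar z_j$ and the $E_j$. By pigeonholing, there is $h\in[1,C]\cdot N^{3\tau}/(N\omega)$ such that no distance between these points lies in $[h/10,10h]$.

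The poles are then covered by disjoint discs of radius $h$ centered at some of the $E_j$. The residues sum to $\operatorname{res}r$. Hence $|r|\ge|\operatorname{res}r|/(kh)$ at some point of one boundary circle. On the corresponding annulus $h\le|\lambda-E_j|\le2h$, each linear factor of $r$ varies by a bounded ratio. So $|r|\ge c|\operatorname{res}r|/h$ on the whole annulus.

Since $E_j\in I_\omega$, one of the intervals $E_j\pm[h,2h]$ lies in $[-2+\omega^2,2-\omega^2]$. It contains at least $cN^{3\tau}$ eigenvalues, and hence one with index in $\mathcal O$. Apply this to each $r_p$ and use (3.7). ∎

### Proof of Proposition 4

By Schur's formula,
$$S_j:=(G(z_j)_{JJ})^{-1}=H_{JJ}-z_j-X^*(B-z_j)^{-1}X .$$
Replacing $H$ by $H+a$ adds $a$ to every $S_j$. A real linear functional of $S=(S_j)$ has the form
$$\ell(S)=\sum_j\operatorname{Tr}\big(\Theta_j\operatorname{Re}S_j+\Theta_j'\operatorname{Im}S_j\big),\qquad\Theta_j,\Theta_j'\in\mathrm{Herm}_k .$$
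Put $\Theta=\sum_j\Theta_j$. We claim that
$$\mathbb Ee^{i\ell(S)}\text{ is negligible if $|\ell|$ is tame and }|\Theta|\ge L^2/\omega. \tag{3.8}$$

Up to terms independent of $X$, the quantity $-\ell(S)$ is the Hermitian form
$$\mathfrak q(X)=\sum_{p,b}X_b^*R_{pb}(B)X_p,\qquad R(\lambda)=\sum_j\Big(\Theta_j\operatorname{Re}\frac1{\lambda-z_j}+\Theta_j'\operatorname{Im}\frac1{\lambda-z_j}\Big).$$
The entries of $R$ lie in $\mathcal R$, and $\operatorname{res}R=\Theta$. Choose a column $b$ of $\Theta$ of norm at least $|\Theta|/\sqrt k$.

Let $\tilde X$ be $X$ with column $b$ resampled. Put $Y=X+\tilde X$, $\zeta=\sqrt N(X_b-\tilde X_b)$ and $w=w((R_{pb})_p)$. Then
$$\mathfrak q(X)-\mathfrak q(\tilde X)=\operatorname{Re}(\zeta^*w)/\sqrt N .$$
Exchanging $X_{lb}$ and $\tilde X_{lb}$ preserves the joint law, fixes $w$, and changes the sign of $\zeta_l$. By Cauchy–Schwarz, and then averaging over these exchanges,
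$$|\mathbb Ee^{i\ell(S)}|^2\le\mathbb E\prod_l\cos\frac{\operatorname{Re}\bar\zeta_lw_l}{\sqrt N}\le\mathbb E\exp\Big(-\frac12\sum_l\sin^2\frac{\operatorname{Re}\bar\zeta_lw_l}{\sqrt N}\Big).$$

The pair $(Y,\zeta)$ is independent of $B$ and satisfies the assumptions of Lemma 5 w.v.h.p. Let $Q$ be an orthonormal basis of $\{w(r):r\in\mathcal R^k\}$, a space of dimension at most $2k^2$. We have
$$Bw(r)=w(\lambda r-\operatorname{res}r)+Y\operatorname{res}r ,$$
and (3.6) gives $|\operatorname{res}r|\le\|w(r)\|$. Together with the first bound in (3.6), this shows that $Q$ is a frame w.v.h.p. Moreover, $w/\sqrt N=Q\theta$ with $L\le|\theta|\le CN|\ell|/\varepsilon$, again by (3.6). Lemma 5, applied conditionally on $(Y,\zeta)$ for each $m\le2k^2$, proves (3.8).

On the set $\{\operatorname{Im}S_j\le-\varepsilon/N\}$, the function $F$ is Lipschitz in $S$ with a tame constant. Extend it to all $S$. Cut it off outside a ball of tame radius that contains $S$ and all the shifts $S+a$ w.v.h.p.

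Now mollify with a kernel whose Fourier transform is supported in $|\ell|\le\exp(N^{\gamma_1})$. Here $\gamma_1$ is smaller than the exponents in (3.8), and the tameness exponent for $f$ and $1/\varepsilon$ is taken smaller than $\gamma_1$. The uniform error is negligible. The mollified function is $\int e^{i\ell(S)}\,\mathfrak m(d\ell)$, where $\|\mathfrak m\|\le\exp(CN^{\gamma_1})$.

Up to a negligible error, the difference in the proposition equals
$$\int(1-\hat K(\Theta))\,\mathbb Ee^{i\ell(S)}\,\mathfrak m(d\ell).$$
The first factor is negligible for $|\Theta|\le L^2/\omega$. The second is negligible otherwise. ∎

## 4. Upper bounds

Let $\square(y,\varepsilon)=y+[-\varepsilon,\varepsilon]^k$ and
$$\mathfrak v(y,\varepsilon)=\varepsilon^k\prod_{i<j}\min(1,|y_i-y_j|+\varepsilon)^\beta .$$

**Lemma 7 (volume bound).** Let $H$ be any self-adjoint matrix, and let $\Lambda\ge1$ and $\varepsilon\le1$. Consider the set of $a\in\mathrm{Herm}_k$, $|a|\le1$, for which there are vectors $w_1,\dots,w_k$ with
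$$\|w_j\|\le1,\qquad\|(N(H+a)-y_j)w_j\|\le\varepsilon,\qquad\|V\|,\|V^{-1}\|\le\Lambda,$$
where $V=\sqrt N(w_1|_J,\dots,w_k|_J)$. This set has volume at most $C\Lambda^C\mathfrak v(y,\varepsilon)$.

*Proof.* Split the set into $C\Lambda^C$ classes, in each of which $\|V_0^{-1}V-1\|\le c$ for one admissible $V_0$. Take $a,a'$ in the same class, with vectors $w_i,w_j'$. Then
$$(V^*(a'-a)V')_{ij}=\langle w_i,N(H+a')w_j'\rangle-\langle N(H+a)w_i,w_j'\rangle .$$
The absolute value of this entry is at most $|y_i-y_j|+2\varepsilon$, and also at most $2\Lambda^2$.

Let $b\in\mathbb R^d$ list the real coordinates of $V_0^*aV_0$. For small $c$, we obtain
$$|b_p-b_p'|\le s_p+\tfrac12|b-b'|_\infty, \tag{4.1}$$
where $s_p=2\Lambda^2\min(1,|y_i-y_j|+\varepsilon)$ if the coordinate $p$ belongs to the entry $(i,j)$.

Order the coordinates so that $s_1\ge\dots\ge s_d$. By (4.1), the class has diameter at most $2s_1$ in the maximum norm. Given a piece of diameter at most $2s_p$, subdivide its first $p$ coordinates into intervals of length $s_{p+1}$. This gives at most $(3s_p/s_{p+1})^p$ pieces. By (4.1), each has diameter at most $2s_{p+1}$. The volume in the variable $b$ is therefore at most
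$$(2s_d)^d\prod_{p<d}(3s_p/s_{p+1})^p=C\prod_ps_p\le C\Lambda^{2d}\mathfrak v(y,\varepsilon).$$
Returning to the variable $a$ costs a factor $C\Lambda^{2d}$. ∎

Fix a sequence $\kappa_N\in(0,1]$ with $\kappa_N=N^{-o(1)}$. Call $y$ a *bulk point* if $|y_j|/N\le2-\kappa_N$ for all $j$. For bulk points we use $\omega=\sqrt{\kappa_N}/2$, so that $\omega^{-1}\le L$.

**Proposition 8.** Let $y/N\in I_\omega^k$ and $\varepsilon\le1$, with $1/\varepsilon$ tame. For small $\delta$, up to a negligible error,
$$\mu_k(\square(y,\varepsilon))\le L^C\omega^{-d}\,\mathfrak v(y,\varepsilon)\;\mathbb P\big(\exists\alpha:\ |x_\alpha-y_1|\le\varepsilon+C\omega\big). \tag{4.2}$$
In particular, for each $\tau>0$ and every bulk point $y$,
$$\mu_k(\square(y,\varepsilon))\le N^\tau\mathfrak v(y,\varepsilon). \tag{4.3}$$

*Proof.* Let $D_J$ be the coefficient of $t_1\cdots t_k$ in $\det\sum_jt_j\Pi_j$. For a tuple $\alpha$, write $V_\alpha=(v_{\alpha_1},\dots,v_{\alpha_k})$. The Cauchy–Binet formula gives
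$$D_J=\sum_{\alpha\text{ distinct}}|\det V_\alpha|^2\prod_j\phi_j(x_{\alpha_j}),\qquad\sum_{|J|=k}|\det V_\alpha|^2=N^k. \tag{4.4}$$
So the number of tuples in the cube is at most $2^kN^{-k}\sum_JD_J$.

By (2.1), w.v.h.p. $\operatorname{Tr}\Pi_j\le L/2$ for all $j$ and $J$, and then $D_J\le L^k$. If the cube contains a tuple, the terms with $D_J<2/L$ and those with $J$ meeting the nonzero rows of $A$ make up at most half of the sum. Hence the number of tuples is w.v.h.p. at most $CL^kN^{-k}\sum_JF_J$, summed over sets $J$ avoiding those rows. Here $F_J\in[0,1]$ is a Lipschitz function of $(\Pi_j)$ that equals $1$ on $\{D_J\ge2/L,\ \operatorname{Tr}\Pi_j\le L/2\}$ and is supported in $\{D_J\ge1/L,\ \operatorname{Tr}\Pi_j\le L\}$.

Apply Proposition 4 to $F_J$. It remains to bound $\int|K(a)|F_J(H+a)\,da$.

Suppose $F_J(H+a)\ne0$. Expand each $\Pi_j$ in its eigenvectors and use the multilinearity of $D_J$. This gives vectors $g_j\in\mathbb F^k$ with
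$$\Pi_jg_j=|g_j|^2g_j,\qquad|g_j|^2\le L,\qquad|\det(g_1,\dots,g_k)|^2\ge k^{-k}/L .$$
Regard $g_j$ as a vector in $\mathbb F^N$ supported on $J$, and put
$$w_j=\sqrt N\,\phi_j(N(H+a))\,g_j/|g_j|^2 .$$
Then $\sqrt Nw_j|_J=g_j$. Since $\phi_j^2\le\phi_j$, we have $\|w_j\|\le1$. Since $(x-y_j)^2\phi_j^2\le\varepsilon^2\phi_j$, we have $\|(N(H+a)-y_j)w_j\|\le\varepsilon$. By Lemma 7, the integral is at most $L^C\omega^{-d}\mathfrak v(y,\varepsilon)$.

The integral vanishes unless some $N(H+a)$ with $|a|\le\omega/L$ has an eigenvalue within $\varepsilon$ of $y_1$. By (2.1) and first-order perturbation theory, w.v.h.p. such a perturbation moves each $x_\alpha$ by at most $C\omega$. This proves (4.2). Taking $\delta$ small gives (4.3). ∎

## 5. Localization and comparison

Fix a bulk point $y^0$, and let $\Omega_s=\bigcup_j(y^0_j-s/L,\ y_j^0+s/L)$. For $i=1,2$, choose a smooth $h_i:\mathbb R\to[0,1]$ that equals $1$ on $\Omega_i$, is supported in $\Omega_{i+1}$, and satisfies $|h_i^{(q)}|\le C_qL^q$. Let $\chi$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Put
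$$M=Nh_1(NH),\qquad W_J(H)=\chi\big(k+1-\operatorname{Tr}h_2(NH)\big)\,\chi(L\det M_{JJ})\,\det M_{JJ}.$$

For $L$-regular $H$, the entries of $M$ and the trace $\operatorname{Tr}h_2(NH)$ are $O(L^C)$. The same holds for their derivatives of any fixed order in the entries of $H$. To see this, use the Helffer–Sjöstrand formula, with an almost analytic extension of high order supported in $|\operatorname{Im}z|\le1/(NL)$. By (2.1), a $q$-th derivative of $G_{ij}(z)$ is at most $C_q(L/(N|\operatorname{Im}z|))^{q+1}$. Integration gives the bound $C_qL^{2q+1}$.

Let $f$ be smooth, with $|f|\le1$ and a tame Lipschitz constant. Suppose it is supported in $\square(y,\varepsilon)\subset\square(y^0,1/(2L))$, with $1/\varepsilon$ tame. Define
$$F(H)=\sum_{\alpha\text{ distinct}}f(x_\alpha),\qquad\Phi_f(H)=N^{-k}\sum_{|J|=k}\int K(a)\,(FW_J)(H+a)\,da .$$

On $\operatorname{supp}F\cap\operatorname{supp}W_J$, exactly $k$ of the $x_\alpha$ lie in $\overline{\Omega_2}$, and they all lie in $\Omega_1$. Let $U$ be the matrix of their eigenvectors and $V=\sqrt NU|_J$. Near such a point, $M=NUU^*$ and $M_{JJ}=VV^*$. At the point itself, $|\det V|^2\ge1/(2L)$. For $L$-regular $H$, we thus have $\|V^{\pm1}\|\le L^C$ at $H+a$. Lemma 7 gives
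$$\operatorname{vol}\{a\in\operatorname{supp}K:\ H+a\in\operatorname{supp}F\cap\operatorname{supp}W_J\}\le L^C\mathfrak v(y,\varepsilon). \tag{5.1}$$

**Lemma 9.** We have $\mu_k(f)=\mathbb E\Phi_f(H)+O(L^{-1/2}\mathfrak v(y,\varepsilon))$, and likewise for $H'$.

*Proof.* Use (4.4) with centre $y'$ and width $\varepsilon'$, and integrate against $(\pi\varepsilon')^{-k}f(y')\,dy'$. This replaces $\prod_j\phi_j$ by the convolution of $f$ with a product of Poisson kernels of width $\varepsilon'$.

Take $\varepsilon'=\exp(-N^{\gamma'})$, with $\gamma'$ small enough for Proposition 4. Take the tameness exponent of $f$ and $1/\varepsilon$ smaller than $\gamma'$. The convolution then differs negligibly from $f$. Applying Proposition 4 to $D_J$ gives, up to a negligible error,
$$\mu_k(f)=N^{-k}\sum_J\int K(a)\,\mathbb E\Big[\sum_\alpha f(x_\alpha)|\det V_\alpha|^2\Big](H+a)\,da .$$

If $\Omega_3$ contains at most $k$ eigenvalues, the bracket differs from $FW_J$ by at most $L^{-1}\sum_\alpha|f(x_\alpha)|$. Otherwise the difference is w.v.h.p. at most $N^\tau$ times the number of distinct $(k+1)$-tuples in $\square(y,\varepsilon)\times\Omega_3$.

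Apply (4.3) to the matrix $H+a$, for both $k$ and $k+1$. In the second case, cover $\Omega_3$ by $C/(L\varepsilon)$ intervals of length $\varepsilon$. The expected difference is $O(N^{2\tau}L^{-1}\mathfrak v(y,\varepsilon))$. Take $\tau=\delta/4$ and use $\|K\|_1\le C$. ∎

**Proposition 10 (comparison at small scales).** There is $c>0$ with the following property. Let $y$ be a bulk point, and let $\varepsilon\le N^{-1/4}$ with $1/\varepsilon$ tame. If $f$ is smooth, supported in $\square(y,\varepsilon)$, bounded by $1$, and has a tame Lipschitz constant, then
$$|\mu_k(f)-\mu_k'(f)|\le N^{-c}\,\mathfrak v(y,\varepsilon).$$

*Proof.* Take $y^0=y$. Let $e$ be the self-adjoint matrix corresponding to one real coordinate of $H$. Define
$$\xi=M_{JJ}^{-1}(MeM)_{JJ}M_{JJ}^{-1}\in\mathrm{Herm}_k .$$
On $\operatorname{supp}F\cap\operatorname{supp}W_J$ we have $V^*\xi V=NU^*eU$. So the perturbation $e$ and the corner perturbation $\xi$ have the same compression to the range of $U$. First-order perturbation theory gives $\partial_eF=\langle\xi,\nabla_aF\rangle$.

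Let $w(H,a)$ be a smooth weight supported in the support of $K(a)W_J(H+a)$. Integration by parts in $a$ yields
$$\partial_e\int wF(H+a)\,da=\int\big(\partial_ew-\operatorname{div}_a(w\xi)\big)F(H+a)\,da .$$
No derivative of $F$ remains. Iterate this identity, starting from $w=KW_J$, and use (5.1). For $L$-regular $H$, we get
$$|\partial_e^q\Phi_f(H)|\le L^C\mathfrak v(y,\varepsilon),\qquad q\le5 .$$

Now replace the real coordinates of $H$ by those of $H'$, one at a time. At each step, expand $\Phi_f$ about the matrix in which that coordinate is zero. W.v.h.p. the coordinate is at most $N^{-1/4}$ in size and all the matrices involved are $L$-regular. On the complementary event use $|\Phi_f|\le N^C$.

Expand to fourth order for off-diagonal coordinates, and to second order for diagonal ones. By (I2),
$$|\mathbb E\Phi_f(H)-\mathbb E\Phi_f(H')|\le L^C\mathfrak v\,\big[N^2(tN^{-2}+N^{-5/2})+N(tN^{-1}+N^{-3/2})\big]\le CL^CN^{-1/4}\mathfrak v .$$
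Take $\delta$ small and apply Lemma 9. ∎

## 6. Proof of Theorem 1 and Corollary 2

**Lemma 11.** We have $p_k=r_k|\Delta|^\beta$, where $r_k$ is bounded and Lipschitz, and $r_k(0)>0$.

*Proof.* The function $p_k$ is also the limit of the correlation functions of the circular ensemble with $n$ points. At unit density, these are
$$r^{(n)}(x)\prod_{i<j}\Big|\frac n\pi\sin\frac{\pi(x_i-x_j)}n\Big|^\beta,\qquad r^{(n)}(x)=c_n\,\mathbb E\prod_j|Z(x_j)|^\beta .$$
Here $Z(x)$ is the characteristic polynomial of the ensemble with $n-k$ points, evaluated at $e^{2\pi ix/n}$.

Rotation invariance and Bernstein's inequality in $L^{k\beta}$ give $\|Z'(x)\|_{k\beta}\le2\pi\|Z(0)\|_{k\beta}$. By Hölder's inequality, $r^{(n)}\le r^{(n)}(0)$ and $|\partial_jr^{(n)}|\le2\pi\beta\,r^{(n)}(0)$. In particular, $r^{(n)}\ge r^{(n)}(0)/2$ on a fixed neighbourhood of $0$. Convergence off the diagonals shows that $r^{(n)}(0)$ is bounded. The limit $r_k$ is therefore Lipschitz. It is maximal at $0$ and not identically zero. ∎

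Let $r(x)|\Delta(x)|^\beta=\varrho(E)^kp_k(\varrho(E)(x-NE))$. All points below lie within a bounded distance of $(NE,\dots,NE)$.

Put $\varepsilon_0=\exp(-N^c)$ and $\varepsilon=\varepsilon_0^{2d+4}$. We choose $c$ last, so that $1/\varepsilon$ is tame. Let $\varphi_\varepsilon$ be a rescaled smooth probability density supported in $[-\varepsilon,\varepsilon]^k$. For $y$ whose coordinates are at mutual distance at least $4\varepsilon$, put
$$f_y(x)=\varphi_\varepsilon(x-y)/|\Delta(x)|^\beta .$$
Then $\|f_y\|_\infty\mathfrak v(y,\varepsilon)\le C$. We will show that, for some $c'>0$,
$$\mu_k(f_y)=r(y)+O(N^{-c'}). \tag{6.1}$$
By symmetry, it suffices to work in the convex set $\mathcal C=\{y:y_{j+1}-y_j\ge4\varepsilon\}$.

*Step 1: a Lipschitz bound.* Centre the cutoffs at $y^0\in\mathcal C$. Let $y\in\mathcal C$ with $|y-y^0|_\infty\le1/(4L)$. We claim that, for every $L$-regular matrix,
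$$|\nabla_y\Phi_{f_y}|\le L^C. \tag{6.2}$$
We treat $\partial_{y_1}$, as the other derivatives are identical.

On the support of the integrand, label the $k$ eigenvalues in $\Omega_1$ as $x_1<\dots<x_k$. Then $F=f_y(x_1,\dots,x_k)$. Let $v^j=M_{JJ}^{-1}v_j$, the basis dual to $v_1,\dots,v_k$. Consider the vector field
$$\xi=v^1(v^1)^*=M_{JJ}^{-1}v_1v_1^*M_{JJ}^{-1}$$
in the variable $a$. It satisfies $\partial_\xi x_j=v_j^*\xi v_j=\delta_{1j}$.

To compute its divergence, use the perturbation formula in a direction $b\in\mathrm{Herm}_k$:
$$\partial_b(v_1v_1^*)=\sum_{\alpha\ne1}\frac{v_\alpha(v_\alpha^*bv_1)v_1^*+\text{adjoint}}{x_1-x_\alpha}.$$
The eigenvalues outside $\Omega_2$ satisfy $|x_1-x_\alpha|\ge1/L$. Their sum $\sum v_\alpha v_\alpha^*/(x_1-x_\alpha)$ is $O(L^C)$. Indeed, with $z=(x_1+i/L)/N$, it differs from $-G(z)_{JJ}$ by $O(\operatorname{Tr}\operatorname{Im}G(z)_{JJ}+L\|V\|^2)$, and (2.1) applies. Derivatives of $M_{JJ}^{-1}$ also contribute $O(L^C)$.

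For $2\le j\le k$, consider the linear map
$$b\mapsto v^j(v_j^*bv_1)(v^1)^*+\text{adjoint}.$$
In the coordinates $V^*bV$, it is the projection onto the entries $(j,1)$ and $(1,j)$. Its trace is therefore $\beta$. Hence
$$\operatorname{div}_a\xi=\sum_{j=2}^k\frac\beta{x_1-x_j}+O(L^C).$$
On the other hand, the definition of $f_y$ gives
$$-\partial_{y_1}f_y=\partial_{x_1}f_y+\sum_{j=2}^k\frac{\beta f_y}{x_1-x_j}.$$
The singular terms agree, so $-\partial_{y_1}F=\operatorname{div}_a(F\xi)+O(L^C)F$. Integrate by parts against $KW_J$ and use (5.1). This proves (6.2).

*Step 2: identifying the value.* Let $\sigma=L^{-C-2}$, with $C$ as in (6.2). Average $f_{y^0+u}$ over $u$, using a rescaled smooth probability density supported in
$$\sigma\big((10,20,\dots,10k)+[-1,1]^k\big).$$
Call the result $g$. By Lemma 9 and (6.2),
$$\mu_k'(f_{y^0})=\mu_k'(g)+O(L^{-1/2}).$$
The support of $g$ is at distance at least $\sigma$ from the diagonals, so $\|g\|_{C^q}\le L^{C'}$. By (I3) and Lemma 11,
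$$\mu_k'(g)=r(y^0)+O(\sigma+L^{C'}N^{-c_0}).$$
Taking $\delta$ small proves (6.1) for $H'$. Proposition 10 transfers it to $H$.

*Step 3: boxes.* Express $Q$ in the variables $x$. Its sides are then at least $\varepsilon_0$, so $\int_Q|\Delta|^\beta\ge\varepsilon_0^d/C$. Integrate (6.1) against $|\Delta(y)|^\beta dy$ over the points of $Q$ whose coordinates are at mutual distance at least $\sqrt\varepsilon$.

The resulting test function is $O(1)$ everywhere. It equals $\mathbf 1_Q(1+O(\sqrt\varepsilon))$ outside a bounded set $\mathcal Z$ of points within $2\sqrt\varepsilon$ of $\partial Q$ or of a diagonal. Cover $\mathcal Z$ by cubes of side $\sqrt\varepsilon$ and apply (4.3). This gives
$$\mu_k(\mathcal Z)+\operatorname{vol}\mathcal Z\le N\sqrt\varepsilon\le\varepsilon_0^{d+1}.$$
Theorem 1 follows. ∎

For Corollary 2, use the inequalities
$$\binom{\mathcal N_I}k-(k+1)\binom{\mathcal N_I}{k+1}\le\mathbf 1(\mathcal N_I\ge k)\le\binom{\mathcal N_I}k .$$
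Apply Theorem 1 and Lemma 11, noting that $d_{k+1}\ge d_k+1$. This gives the corollary with
$$a_{k,\beta}=\frac{r_k(0)}{k!}\int_{[0,1]^k}|\Delta|^\beta .$$
The classical values $r_1=1$ and $r_2(0)=\beta\pi^2/6$ give the stated constants. ∎

## 7. Proof of Theorem 3

Put $\varepsilon=N^{-1/(\beta+1)}$, and consider the process of all pairs,
$$\Xi=\sum_{i<j}\delta_{(\lambda_i,\,(x_j-x_i)/\varepsilon)}.$$
Define $\Xi'$ and $\Xi^G$ in the same way.

The bulk configurations of $m$ points within $O(\varepsilon)$ of each other are covered by $O(N/\varepsilon)$ cubes of side $\varepsilon$. For these cubes,
$$\sum\mathfrak v\le CN\varepsilon^{d_m-1}\le\begin{cases}C,&m=2,\\ CN^{-3/2},&m\ge3.\end{cases} \tag{7.1}$$
By (4.3), with probability tending to one there is no such bulk triple. So $\Xi$ agrees locally with the process of consecutive gaps.

Theorem 1 shows that $\mathbb E\,\Xi(I\times[0,s])$ converges to the mass assigned by (1.1), for every compact interval $I\subset(-2,2)$. In particular, no mass accumulates at $u=0$.

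### Part (a)

Let $\psi\ge0$ be smooth and compactly supported in $(-2,2)\times(0,\infty)$. Expand $\Xi(\psi)^p$ according to which indices coincide. Then $\mathbb E\,\Xi(\psi)^p$ is a finite sum of terms $\mu_k(f)$, indexed by multigraphs with $p$ edges and no isolated vertices.

On the support of $f$, the points of each connected component lie within $O(\varepsilon)$ of each other. Take a partition of unity at scale $\varepsilon$. By (7.1), the total $\sum\mathfrak v$ is bounded. Proposition 10 gives
$$\mathbb E\,\Xi(\psi)^p-\mathbb E\,\Xi'(\psi)^p\to0. \tag{7.2}$$

For compact $\mathcal K$, the variable $\Xi^G(\mathcal K)$ is bounded in every $L^p$. For the GOE this is (I5). For the GUE, the Hadamard–Fischer inequality bounds the terms with disjoint pairs by products of first moments. The remaining terms tend to zero by (4.3) and (7.1).

Now use the coupling (I4). By (I1), a pair contributing to $\Xi'(\psi)$ or $\Xi^G(\psi)$ has $j-i\le N^\tau$. Its rescaled gap therefore changes by at most $N^{\tau-1/6}$, and its location by at most $CN^{\tau-1}$. Outside an event of probability $O(N^{-D})$, we get
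$$|\Xi'(\psi)-\Xi^G(\psi)|\le N^{-1/8}\,\Xi^G(\mathcal K),$$
where $\mathcal K$ is a compact neighbourhood of $\operatorname{supp}\psi$.

Together with (7.2) and (I5), this shows that all moments of $\Xi(\psi)$ converge to those of the corresponding Poisson integral. These moments determine its law. This proves (a).

### Part (b)

Now $\beta=1$ and $\varepsilon=N^{-1/2}$. Since $\int_{-2}^2(4-E^2)^{3/2}dE=6\pi$, the intensity (1.1) gives $(-2,2)\times[0,s]$ the mass $s^2/16$. By (a), it suffices to prove
$$\lim_{\kappa\to0}\limsup_{N\to\infty}\mathbb E\,\Xi\big(\{|E|\ge2-\kappa\}\times[0,s]\big)=0. \tag{7.3}$$

*Near the edge.* For $\omega=N^{-0.35}$, the set $I_\omega$ contains the whole spectrum w.v.h.p. Decompose it into shells $I_\omega\setminus I_{2\omega}$, where $\omega=2^jN^{-0.35}$. Each shell, even enlarged by $C/N$, contains at most $C(N\omega^3+L)$ eigenvalues w.v.h.p.

Cover the close pairs in a shell by cubes $\square((y,y),C_s\varepsilon)$, with centres $y$ spaced by $\varepsilon$. Apply (4.2) with $k=2$ and $d=3$. Since $\omega\ge\varepsilon$, each eigenvalue is within $C_s\varepsilon+C\omega$ of $O(\omega/\varepsilon)$ centres. The expected number of close pairs in the shell is thus at most
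$$L^C\omega^{-3}\varepsilon^3\cdot\frac\omega\varepsilon\,(N\omega^3+1)=L^C\Big(\omega+\frac1{N\omega^2}\Big)\le L^C(\omega+N^{-0.3}).$$
Fix $b>0$, sum over $\omega\le CN^{-b/2}$, and take $\delta$ small. The region $|E|\ge2-N^{-b}$ then contributes $o(1)$. By a diagonal argument, there is a sequence $\kappa_N=N^{-o(1)}$, tending to zero, such that $|E|\ge2-\kappa_N$ contributes $o(1)$.

*The intermediate region.* Choose a smooth function $0\le\psi\le1$ that equals $1$ on $\{2-\kappa\le|E|\le2-\kappa_N\}\times[-s,s]$ and is supported in $\{2-2\kappa\le|E|\le2-\kappa_N/2\}\times[-2s,2s]$.

By Proposition 10 and (7.1), the expectation of $\sum_{i\ne j}\psi(\lambda_i,(x_j-x_i)/\varepsilon)$ changes by $o(1)$ when $H$ is replaced by $H'$. By (I4), it is then at most
$$2\,\mathbb E\,\Xi^G\big(\{|E|\ge2-3\kappa\}\times[0,3s]\big)+o(1).$$
For the GOE, the total first moment tends to $(3s)^2/16$ by (I5). The first moment over $|E|\le2-3\kappa$ tends to the corresponding mass of (1.1). The difference tends to zero as $\kappa\to0$. This proves (7.3), and hence Theorem 3. ∎
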